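\documentclass{amsart}

\usepackage{amsthm,amssymb}
\usepackage{enumerate}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sing}{\operatorname{sing}}

\newtheorem{theorem}{Theorem}

\begin{document}

\title[Anisotropic Stationary Varifolds]{The Sharp Maximum Principle and Unique Continuation for Anisotropic Stationary Varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two $m$-dimensional varifolds of codimension one that are stationary for an elliptic integrand cannot meet in a nonempty set of $(m-1)$-dimensional measure zero, provided one of the supports has locally finite area. We deduce a sharp unique continuation theorem. The proofs use no monotonicity formula and no regularity theory for varifolds. We also show that closed sets of $(m-1)$-dimensional measure zero are removable for the maximum principle, and we treat varieties with bounded mean curvature.
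\end{abstract}

\maketitle

Let $U$ be an open subset of $\RR^n$, where $n\ge 3$, and let $m=n-1$. An {\em elliptic integrand} on $U$ is a smooth positive function $F(x,p)$ on $U\times(\RR^n\setminus\{0\})$ that is positively homogeneous of degree one in $p$ and whose Hessian $F_{pp}(x,p)$ is positive definite on $p^\perp$. We write $F^-(x,p)=F(x,-p)$, and we call $F$ {\em even} if $F^-=F$.

An even integrand assigns the energy $\int_V F(x,\nu)$ to a hypersurface $V$ with unit normal $\nu$. Under the flow of a compactly supported $C^1$ vectorfield $X$, the energy changes at the rate
\begin{equation}\label{firstvariation}
 \delta_FV(X)=\int \Big( F_x(x,\nu)\cdot X+F(x,\nu)\Div X-\nu\cdot DX\,F_p(x,\nu)\Big)\,dV.
\end{equation}
This formula makes sense for every $m$-dimensional varifold $V$, that is, for every Radon measure on the set of pairs $(x,\pm\nu)$. We say that $V$ is {\em $F$-stationary} if $\delta_FV=0$. We denote the weight measure of $V$ by $\mu_V$ and the support of $\mu_V$ by $\spt V$. Closures and boundaries are taken in $U$.

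The class of elliptic integrands is preserved by changes of coordinates, and it contains the area integrand of every Riemannian metric. Thus the results below about $x$-dependent integrands hold on manifolds as well.

\begin{theorem}[Strong Maximum Principle for Pairs of Stationary Varifolds]\label{main}
Let $F$ be an even elliptic integrand on $U$, and let $V$ and $W$ be $F$-stationary $m$-dimensional varifolds in $U$. Suppose that either
\begin{enumerate}[\upshape (a)]
\item $\spt V$ has locally finite $\Hh^m$ measure, or
\item $V$ is an integral varifold and $F$ does not depend on $x$.
\end{enumerate}
If
\[
  \Hh^{m-1}(\spt V\cap\spt W)=0,
\]
then $\spt V$ and $\spt W$ are disjoint.
\end{theorem}

Two crossing hyperplanes show that zero $\Hh^{m-1}$ measure cannot be replaced by locally finite $\Hh^{m-1}$ measure. Neither varifold is assumed to be minimizing or stable, and $W$ need not be rectifiable. We do not know whether the theorem remains true with neither (a) nor (b).

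For the area integrand, Simon~\cite{Sim87} proved a strong maximum principle for pairs of minimizing hypersurfaces. Ilmanen~\cite{Ilm96} proved Theorem~\ref{main} for pairs of stationary integral varifolds, with $\Hh^{m-2}$ in place of $\Hh^{m-1}$, and Wickramasekera~\cite{Wic14a,Wic14b} obtained the optimal exponent. Those proofs pass to tangent cones, so they depend on the monotonicity formula, which is essentially peculiar to area~\cite{All74}. The last two also depend on the regularity and compactness theory for stable minimal hypersurfaces. For other elliptic integrands, Solomon and White~\cite{SW89} proved a strong maximum principle when one of the two varieties is smooth. It has been an open problem whether there is such a principle for two singular stationary varifolds, even under Ilmanen's hypothesis. Theorem~\ref{main} shows that there is, with the optimal exponent, and Theorem~\ref{continuation} below extends the two theorems of~\cite{Wic14b} to all even elliptic integrands. In the case of area, we obtain proofs of Wickramasekera's theorems that are independent of his regularity theory.

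We will deduce Theorem~\ref{main} from a statement about closed sets. If $u$ is a smooth function with $Du\ne0$, let
\[
   H_Fu=\Div\big(F_p(x,Du)\big)
\]
be the $F$-mean curvature of its level sets. Following~\cite{Whi16} and~\cite{DDH19}, we call a relatively closed subset $S$ of an open set an {\em $(F,h)$-set} in that open set if $H_Fu(q)\le h$ whenever $u$ is smooth, $u|S$ has a local maximum at $q$, and $Du(q)\neq 0$. Here $h$ may be any real number.

\begin{theorem}\label{separation}
Let $F$ be an elliptic integrand on $U$, not necessarily even, and let $Z$ be a closed subset of $U$ with $\Hh^{m-1}(Z)=0$. Let $A$ be an $(F,h)$-set in $U\setminus Z$, and let $B$ be an $(F^-,-h)$-set in $U\setminus Z$. Suppose that $\partial A$ or $\partial B$ has locally finite $\Hh^m$ measure in $U$. If $A$ and $B$ are disjoint, then so are their closures in $U$.
\end{theorem}

No curvature condition is imposed at the points of $Z$. This matters in the applications, because without upper density bounds one cannot extend stationarity across $Z$ by the usual cutoff argument.

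The passage from varifolds to sets rests on the main idea of White's paper~\cite{Whi10}. One multiplies a normal field to a family of barriers by a very steep function of the level. The first variation integrand then has one sign on every plane, so no information about the varifold is needed. Versions of assertion~(1) below for elliptic integrands appear in~\cite{SW89} and~\cite{DDH19}.

\begin{theorem}\label{vectorfield}
Let $F$ be an even elliptic integrand on $U$, and let $F^*(x,\cdot)$ be the norm dual to $F(x,\cdot)$.
\begin{enumerate}[\upshape (1)]
\item Suppose that $h\ge0$ and that $V$ is an $m$-dimensional varifold such that
\begin{equation}\label{bounded}
  \delta_FV(X)\le h\int F^*(x,X)\,F(x,\nu)\,dV
\end{equation}
for all compactly supported $C^1$ vectorfields $X$. Then $\spt V$ is an $(F,h)$-set.
\item For any $h\in\RR$, every nonempty, relatively open subset of an $(F,h)$-set has positive $\Hh^m$ measure.
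\end{enumerate}
\end{theorem}

Theorem~\ref{main} is obtained from these two results as follows. Let $Z=\spt V\cap \spt W$, $A=\spt V\setminus Z$, and $B=\spt W\setminus Z$. By Theorem~\ref{vectorfield}, $A$ and $B$ are $(F,0)$-sets in $U\setminus Z$, and their closures are $\spt V$ and $\spt W$. In case (a), Theorem~\ref{separation} says that these closures are disjoint.

Case (b) reduces to case (a) by the recent anisotropic Michael--Simon inequality of Firester and Tsiamis~\cite{FT26} (see also~\cite{DGPR26}), which we use nowhere else. It states that if $F$ is even, elliptic, and independent of $x$, then
\[
  \mu_{V'}(\RR^n)^{(m-1)/m}\le C\,\|\delta_FV'\|(\RR^n)
\]
for every compactly supported rectifiable $m$-varifold $V'$ with density at least $1$. Let $q\in\spt V$ and $f(r)=\mu_V\BB(q,r)$. Applying the inequality to the restrictions of $V$ to small balls gives $f^{(m-1)/m}\le Cf'$ almost everywhere, so $f(r)\ge cr^m$. Hence $\Hh^m\le C\mu_V$ on $\spt V$.

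\begin{proof}[Proof of Theorem~\ref{vectorfield}]
Suppose that $u|\spt V$ has a local maximum at $q$, that $Du(q)\ne0$, and that $H_Fu(q)>h$. By subtracting $|x-q|^4$ and passing to a small closed ball around $q$, we may assume that $q$ is the only maximum point, and that $Du\ne0$ and $H_Fu>h$ throughout the ball. Add a constant to $u$ so that $u(q)=\eps>0$. Let
\[
  Y=F_p(x,Du),\qquad X=\phi(u)\,Y,
\]
where $\phi(t)=e^{-1/t}$ for $t>0$ and $\phi(t)=0$ for $t\le 0$. If $\eps$ is small, then $\{u\ge0\}\cap\spt V$ lies in the interior of the ball, so we can cut $X$ off away from that set. Note that $F^*(x,X)=\phi(u)$, and that $\phi'(u)\ge\eps^{-2}\phi(u)$ on $\spt V$.

The integrand in~\eqref{firstvariation} is $\phi'(u)Q_1+\phi(u)Q_0$, where
\begin{align*}
 Q_1&=F(x,\nu)F(x,Du)-(\nu\cdot Y)\,(Du\cdot F_p(x,\nu)),\\
 Q_0&=F_x(x,\nu)\cdot Y+F(x,\nu)H_Fu-\nu\cdot DY\,F_p(x,\nu).
\end{align*}
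Let $s\in[0,1]$ be the sine of the angle between $\nu$ and $Du$. Since $F$ is even and elliptic,
\[
  |\nu\cdot Y|\le F(x,\nu)-cs^2,\qquad |Du\cdot F_p(x,\nu)|\le F(x,Du).
\]
Thus $Q_1\ge cs^2$. If $\nu=Du/|Du|$, then $\nu\cdot\partial_jY=F_{x_j}(x,\nu)$ by homogeneity, so $Q_0=F(x,\nu)H_Fu$. Since $Q_0$ is smooth and even in $\nu$, it follows that $Q_0\ge hF(x,\nu)+c-Cs$ for all $\nu$. The positive constants $c$ and $C$ do not depend on $\eps$. Therefore, for small $\eps$,
\[
  \delta_FV(X)\ge\int\phi(u)\big(hF(x,\nu)+c/2\big)\,dV.
\]
This contradicts~\eqref{bounded}, and assertion (1) is proved.

To prove (2), suppose that $S$ is an $(F,h)$-set, that $q\in S$, and that $S_0=S\cap\overline{\BB}(q,2r)$ is compact and has $\Hh^m$ measure zero. Consider the convex function
\[
  \Phi(a)=\max_{x\in S_0}\big(a\cdot x-\tfrac12|x|^2\big),\qquad a\in\BB(q,r).
\]
Where $\Phi$ is differentiable, $D\Phi(a)$ is the point of $S_0$ nearest to $a$, and that point lies in $\BB(q,2r)$. By Alexandrov's theorem, $\Phi$ is twice differentiable almost everywhere. By the area formula, applied to $D\Phi$ on hyperplanes parallel to the coordinate hyperplanes, $D^2\Phi$ has rank less than $m$ almost everywhere. Choose such a point $a\notin S$, let $y=D\Phi(a)$, and let $e$ be a unit vector in the kernel of $D^2\Phi(a)$ that is perpendicular to $a-y$. If $y+z\in S_0$, then the definition of $\Phi(a+te)$ gives
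\[
  (a-y)\cdot z-\tfrac12|z|^2+t\,e\cdot z\le \Phi(a+te)-\Phi(a)-t\,e\cdot y=o(t^2).
\]
Taking $t=L\,e\cdot z$, we see that for every $L>0$ the restriction to $S$ of
\[
  u(y+z)=(a-y)\cdot z+L(e\cdot z)^2-|z|^2
\]
has a local maximum at $y$. But $H_Fu(y)\to\infty$ as $L\to\infty$, a contradiction.
\end{proof}

To prove Theorem~\ref{separation}, we will solve an equation of minimal surface type to get a function $v$ on the complement of $Z$ that takes one value on $A$ and another on $B$. We will then show that $Dv$ is bounded near $Z$ at the intermediate levels. The reason is that $1/|Dv|$ is, up to bounded factors, a positive Jacobi field on the graph. Its integral over the part of the graph above a ball of radius $r$ is at most $Cr^n$, however large the area of that part may be. This bound takes the place of the monotonicity formula.

The idea of putting auxiliary stable hypersurfaces between the two sets is due to Ilmanen~\cite{Ilm96}, and graphs in one higher dimension were used to study parametric integrands in~\cite{SSA77}. When $Z$ is empty, the estimates below follow the method of~\cite{BDM69} and~\cite{Sim76}.

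We first describe the equation. Suppose that $F$ is defined for all $x\in\RR^n$ and is periodic in $x$. Given $\Lambda\ge1$, choose a smooth convex function $g$ such that $g=0$ on $[0,1]$, $g''>0$ on $(1,\infty)$, and $g'(s)=1-\Lambda s^{-2}$ for large $s$. The Hessian of $g(F(x,p))$ in $p$ is positive definite where $F>1$. Let $G(x,p)$ be the sum of $g(F(x,p))$ and a small positive multiple of $\vartheta(p)|p|^2$, where $\vartheta$ is a cutoff function that equals $1$ on a large ball. Then $G$ is smooth, $G_{pp}$ is positive definite everywhere, and $G$ is a constant multiple of $|p|^2$ near $p=0$. Also, there is a $k_0\ge1$ such that
\[
  G=g(F)\quad\text{and}\quad g'(F)=1-\Lambda F^{-2}\ge\tfrac12\qquad\text{where $F\ge k_0$.}
\]
We set
\[
  \Mm v=\Div\big(G_p(x,Dv)\big).
\]

Let $v$ be any smooth function, and let $w=F(x,Dv)$. The following calculations take place in the region $\{w>k_0\}$, and the constants depend only on $F$ and $G$. Let
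\[
 \xi=F_p(x,Dv),\qquad H=\Div\xi,\qquad b=F_{pp}(x,Dv),\qquad a=G_{pp}(x,Dv).
\]
With $g'$ and $g''$ evaluated at $w$, we have
\begin{equation}\label{operator}
  a=g'b+g''\,\xi\otimes\xi,\qquad \Mm v=\Div(g'\xi)=g'H+g''\,\xi\cdot Dw,
\end{equation}
and therefore
\begin{equation}\label{flux}
  a\,Dw=g'\,b\,Dw+(\Mm v-g'H)\,\xi.
\end{equation}
Let $\nu=Dv/|Dv|$, let $\Pi$ be the orthogonal projection onto $\nu^\perp$, and let $\II=\Pi\,D^2v\,\Pi/|Dv|$ be the second fundamental form of the level sets. Then $|H|\le C(1+|\II|)$.

We claim that
\begin{equation}\label{jacobi}
  \Div(a\,Dw)\ge c\,|\II|^2-C+\xi\cdot D(\Mm v),
\end{equation}
and that for every smooth function $f$,
\begin{equation}\label{parts}
  \big|\,b(Dw,Df)+\Div(w\,b\,Df)\,\big|\le C|D^2f|+C(1+|\II|)\,|Df|.
\end{equation}
(The first inequality is a form of the Jacobi equation; compare the Bochner formula in~\cite{OS14}.) Both proofs use the following observation. If $T^{jk}(x,p)$ is homogeneous of degree $-1$ in $p$, and if $T^{jk}p_j=0$ and $T^{jk}p_k=0$, then
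\begin{equation}\label{tangential}
   |T^{jk}(x,Dv)\,v_{jk}|\le C|\II|.
\end{equation}

Write $F_i, F_{ij},\dots$ for derivatives with respect to $p$. Since
\begin{equation}\label{derivatives}
  \partial_j\xi^i=F_{ik}v_{kj}+F_{ix_j},\qquad w_k=F_jv_{jk}+F_{x_k},
\end{equation}
we have $(b\,Dw)^i=\xi^j\partial_j\xi^i+\gamma^i(x,Dv)$, where $\gamma^i=F_{ik}F_{x_k}-F_jF_{ix_j}$ is homogeneous of degree $0$. Taking the divergence gives
\[
 \Div(b\,Dw)-\xi\cdot DH=\trace\big((b\,D^2v)^2\big)+T^{jk}v_{jk}+O(1),
\]
where $T^{jk}=2F_{ik}F_{jx_i}+\partial_{p_k}\gamma^j$. By homogeneity, $T^{jk}p_k=0$. Since $p\cdot\gamma=-F_jF_{x_j}$,
\[
  p_j\,\partial_{p_k}\gamma^j=\partial_{p_k}(p\cdot\gamma)-\gamma^k=-2F_{jk}F_{x_j},
\]
so $T^{jk}p_j=0$ as well. By~\eqref{tangential} and ellipticity,
\[
  \Div(b\,Dw)-\xi\cdot DH\ge c\,|\II|^2-C.
\]
On the other hand, \eqref{operator} and~\eqref{flux} give
\[
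 \Div(a\,Dw)=g'\big(\Div(b\,Dw)-\xi\cdot DH\big)+g''\,b(Dw,Dw)+\xi\cdot D(\Mm v).
\]
This proves~\eqref{jacobi}. The expression inside the absolute value in~\eqref{parts} equals
\[
  (F_kF_{ij}+F_iF_{kj}+FF_{ijk})\,v_{ik}f_j+O(|Df|+|D^2f|).
\]
The coefficient in parentheses is symmetric in $i$ and $k$, and its contraction with $p_k$ is $FF_{ij}-FF_{ij}=0$. Thus~\eqref{parts} also follows from~\eqref{tangential}.

Now let $\Sigma\subset\RR^{n+1}$ be the graph of $v$. We identify functions on $\Sigma$ with functions of $x$, and we let $\nabla$ denote the gradient on $\Sigma$, so that
\[
  |\nabla f|^2=|\Pi Df|^2+\frac{(\nu\cdot Df)^2}{1+|Dv|^2}.
\]
Where $w>k_0$, the area element of $\Sigma$ is comparable to $w\,dx$. Since $g''=2\Lambda w^{-3}$ and $\xi\cdot\nu\ge c$, we have
\begin{equation}\label{comparable}
   c\,|\nabla f|^2\le w\,a(Df,Df)\le C|\nabla f|^2,\qquad |Df|\le Cw|\nabla f|.
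\end{equation}
By~\eqref{derivatives}, $|D^2v|\le C(|Dw|+w+w|\II|)$. The Euclidean mean curvature of $\Sigma$ is
\[
 H_\Sigma=\frac{|Dv|\trace\II}{(1+|Dv|^2)^{1/2}}+\frac{D^2v(\nu,\nu)}{(1+|Dv|^2)^{3/2}},
\]
and so
\begin{equation}\label{euclidean}
  |H_\Sigma|\le C\,(1+|\II|+|\nabla\log w|).
\end{equation}

\begin{theorem}[Gradient Estimate across a Null Set]\label{gradient}
Let $Z$ be a closed subset of $U$ with $\Hh^{n-2}(Z)=0$, and let $v:U\setminus Z\to[-2,2]$ be continuous. Let $O$ be a bounded open subset of $U\times\RR$, and let $\Sigma$ be the part of the graph of $v$ in $O$. Suppose that $\Sigma$ has finite area. Suppose also that on the projection of $\Sigma$, the function $v$ is smooth and satisfies $\Mm v=\lambda v$ for some constant $\lambda\in[0,1]$. Let $k\ge k_0$ and $\Sigma_k=\Sigma\cap\{w>k\}$.
\begin{enumerate}[\upshape (1)]
\item For every $\zeta\in C^\infty_c(O)$,
\begin{equation}\label{caccioppoli}
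 \int_{\Sigma_k}\big(|\nabla\log w|^2+|\II|^2\big)\zeta^2\le C\int_{\Sigma_k}\big(\zeta^2+|\nabla\zeta|^2\big).
\end{equation}
\item If $O$ is a ball of radius $r\le1$ and $\area(\Sigma_k)\le\eps_0r^n$, then $w\le ek$ on the part of $\Sigma$ in the concentric ball of radius $r/2$.
\end{enumerate}
The constants $C$ and $\eps_0>0$ depend only on $F$ and $G$.
\end{theorem}

\begin{proof}
We need second order cutoff functions, as in~\cite{HP70}. Let $Z_0$ be the intersection of $Z$ with the projection of $\spt\zeta$. Cover $Z_0$ by finitely many balls $\BB(x_l,r_l)$, centered in $Z_0$, with $\sum r_l^{n-2}$ small. Let $\beta=\sum_l\beta_0((x-x_l)/r_l)$, where $\beta_0\ge0$ is smooth, compactly supported, and equal to $1$ on the unit ball. Then
\[
  \int\frac{|D\beta|^2}{(1+\beta)^2}=-\int\frac{\beta}{1+\beta}\,\Delta\beta\le C\int|D^2\beta|\le C\sum r_l^{n-2}.
\]
Compose $\beta$ with a fixed smooth function that equals $1$ at $0$ and vanishes on $[1,\infty)$. In this way we get smooth functions $\chi_i:\RR^n\to[0,1]$ that vanish near $Z_0$, that converge to $1$ pointwise off $Z_0$, and that satisfy
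\begin{equation}\label{cutoff}
  \int\big(|D\chi_i|+|D\chi_i|^2+|D^2\chi_i|\big)\,dx\to0.
\end{equation}
Since $v$ is continuous on $U\setminus Z$, each $\zeta\chi_i$ has compact support in $\Sigma$.

Let $\eta$ be a smooth nondecreasing function that vanishes on a neighborhood of $[0,k]$ and that equals $1$ near infinity. For $0<\delta\le1$, let
\[
  \Gamma(s)=\frac{\eta(s)\,s}{1+\delta s}.
\]
Then $\Gamma$ and $s\Gamma'$ are bounded. Moreover
\begin{equation}\label{gamma}
 \Gamma'\ge\frac{\eta}{(1+\delta s)^2},\qquad \Gamma\le s,\qquad \Gamma^2\le s^2\,\Gamma',\qquad 0\le(\Gamma g')'\le C\,\Gamma',
\end{equation}
with $C$ independent of $\eta$ and $\delta$. Let $\chi=\chi_i$ and
\[
  E=\int\big(\Gamma'(w)\,a(Dw,Dw)+c\,\Gamma(w)\,|\II|^2\big)\,\zeta^2\chi^2\,dx<\infty.
\]
Multiply~\eqref{jacobi} by $\Gamma(w)\zeta^2\chi^2$ and integrate. Since $\xi\cdot D(\Mm v)=\lambda w\ge0$, we get
\[
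  E\le C\int\Gamma\zeta^2\,dx-2\int\Gamma\zeta\chi^2\,a(Dw,D\zeta)\,dx-I,
\]
where $I=\int\Gamma\zeta^2\,a(Dw,D\chi^2)\,dx$. By~\eqref{comparable}, \eqref{gamma}, and the Cauchy--Schwarz inequality,
\begin{equation}\label{absorb}
  E\le\tfrac14E+C\int_{\Sigma_k}\big(\zeta^2+|\nabla\zeta|^2\big)+|I|.
\end{equation}

To estimate $I$, we integrate by parts a second time. By~\eqref{flux} and~\eqref{parts},
\begin{align*}
 |I|\le{}&\left|\int w\,b\big(D(\Gamma g'\zeta^2),D\chi^2\big)\,dx\right|\\
  &+C\int\Gamma\zeta^2\Big(|D^2\chi|+|D\chi|^2+(1+|\II|)\,\chi|D\chi|\Big)\,dx.
\end{align*}
Consider the first integrand. Recall that $\zeta$ stands for $\zeta(x,v(x))$. Since $b\,Dv=0$ and $|w\,b|\le C$, the term in which the derivative falls on $\zeta^2$ is bounded by a constant times $|D\chi|$. By~\eqref{gamma}, the other term is at most
\[
   C\,\big(\Gamma'a(Dw,Dw)\big)^{1/2}\,\zeta^2\chi\,\,(w\Gamma')^{1/2}\,|D\chi|.
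\]
Since $\Gamma$ and $w\Gamma'$ are bounded, it follows that
\[
  |I|\le\tfrac14E+C'\int\big(|D\chi|+|D\chi|^2+|D^2\chi|\big)\,dx,
\]
where $C'$ depends on $\eta$, $\delta$, and $\zeta$, but not on $i$. Substitute this in~\eqref{absorb} and absorb the multiples of $E$. Now let $i\to\infty$, then let $\delta\to0$, and finally let $\eta$ increase to the indicator function of $(k,\infty)$. By~\eqref{cutoff}, \eqref{gamma}, \eqref{comparable}, and Fatou's lemma, we obtain~\eqref{caccioppoli}.

We prove (2) by De Giorgi's iteration. Let $O_R$ be the ball of radius $R$ concentric with $O$, and let
\[
  \mathcal{A}(L,R)=\area\big(\Sigma\cap O_R\cap\{\log w>L\}\big).
\]
Suppose that $\log k\le L<L'\le L+1$ and that $0<R'<R\le r$. Choose $\zeta\in C_c^\infty(O_R)$ with $0\le\zeta\le1$, $\zeta=1$ on $O_{R'}$, and $|\nabla\zeta|\le2/(R-R')$. For $M>L'$, let $\tau$ be the piecewise linear function that vanishes outside $[L,M+1]$ and equals $1$ on $[L',M]$. We apply the classical Michael--Simon inequality~\cite{MS73},
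\[
  \Big(\int_\Sigma f^{n/(n-1)}\Big)^{(n-1)/n}\le C\int_\Sigma\big(|\nabla f|+|H_\Sigma|\,f\big),
\]
to $f=\tau(\log w)\,\zeta\chi_i$. Since $w$ is bounded where $\tau(\log w)\ne0$, the term containing $\nabla\chi_i$ tends to $0$ by~\eqref{cutoff}. We bound the other terms by~\eqref{euclidean}, the Cauchy--Schwarz inequality, and~\eqref{caccioppoli} with $e^L$ in place of $k$. Letting $i\to\infty$ and then $M\to\infty$ gives
\[
  \mathcal{A}(L',R')^{(n-1)/n}\le\frac{C\,\mathcal{A}(L,R)}{(L'-L)(R-R')}.
\]
Thus the numbers
\[
  y_l=r^{-n}\mathcal{A}\big(\log k+1-2^{-l},\,(1+2^{-l})\,r/2\big)
\]
satisfy $y_{l+1}\le(C4^ly_l)^{n/(n-1)}$. If $y_0\le\eps_0$ and $\eps_0$ is small, then $y_l\to0$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{separation}]
By symmetry, we may assume that $\partial A$ has locally finite $\Hh^m$ measure. Suppose that the closures of $A$ and $B$ have a common point, which we take to be $0$. Near $0$, the function $F(x,p)-(h/n)\,x\cdot p$ is an elliptic integrand. Using it in place of $F$ decreases $H_F$ by $h$ and increases $H_{F^-}$ by $h$, so we may assume that $h=0$. Now dilate, shrink $U$, and interpolate between $F$ and $|p|$ outside $U$. We may then assume that $U=\BB(0,2)$, that $\Hh^m(\partial A)<\infty$, and that $F$ is defined on $\RR^n$ with period $10$ in each variable. Let $\mathbf{T}$ be the corresponding torus, and let $d_A$ and $d_B$ be the Euclidean distances to $A$ and $B$.

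\smallskip
{\em Step 1: A steep barrier.} For $\kappa\ge1$, let
\[
  \omega(s)=-2+\kappa\sqrt s.
\]
We claim that $\Lambda$ can be fixed so that the following holds for all sufficiently large $\kappa$. Suppose that $v$ is smooth near $x$, that $v-\omega(d_A)$ has a local maximum at $x$, and that $0<d_A(x)=|x-y|\le16\kappa^{-2}$ for some $y\in A$. Then
\begin{equation}\label{barrier}
   \Mm v(x)\le-\kappa^{-2}.
\end{equation}

In this step, the constants $c$ and $C$ depend only on $F$. Let $d=d_A(x)$ and $\nu=(x-y)/d$. After adding a constant to $v$, we can write $v=\omega(u)$ near $x$, where $u$ is smooth and $u\le d_A\le|\cdot-\,y|$, with equality at $x$. Hence $Du=\nu$ and $D^2u(\nu,\nu)\le0$ at $x$. Since $\omega'(d)\ge\kappa^2/8$, we have $w(x)>k_0$ if $\kappa$ is large. Let
\[
  \theta=\omega'(d)\,\frac{g''(w)}{g'(w)},\qquad \alpha=F_{pp}(x,\nu)+\theta\,\xi\otimes\xi.
\]
Then $c\Lambda\kappa^{-2}d\le\theta\le C\Lambda\kappa^{-2}d$. By~\eqref{operator} and~\eqref{derivatives}, at $x$ we have
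\begin{equation}\label{expansion}
 \frac{\Mm v}{g'}=\trace(\alpha\,D^2u)+F_{ix_i}(x,\nu)+\theta\,\xi\cdot F_x(x,\nu)-\frac{\theta\,F(x,\nu)^2}{2d}.
\end{equation}

We transfer $u$ to the point $y$ by a linear map, as in the doubling of variables for viscosity solutions~\cite{IL90}. Regard $\alpha_0=\Pi\alpha\Pi$ and $\alpha_1=F_{pp}(y,\nu)$ as positive definite maps of $\nu^\perp$. Define $R$ by setting $R=\alpha\,\alpha_0^{-1/2}\alpha_1^{-1/2}$ on $\nu^\perp$ and $R\nu=0$. Then $\alpha-R\alpha_1R^{T}$ is a multiple of $\nu\otimes\nu$. The multiple is the Schur complement of $\alpha_0$ in $\alpha$, so it is nonnegative. Therefore
\[
  \trace(\alpha\,D^2u)\le\trace(R\alpha_1R^{T}D^2u).
\]
Since $u\le d_A$, the restriction to $A$ of the function
\[
  z\mapsto u\big(x+R(z-y)\big)-\big|x+R(z-y)-z\big|
\]
has a local maximum at $y$. The gradient of this function at $y$ is $\nu$, and its Hessian is $R^TD^2u\,R-d^{-1}(R-I)^T\Pi(R-I)$. Because $A$ is an $(F,0)$-set,
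\[
  \trace(R\alpha_1R^{T}D^2u)+F_{ix_i}(y,\nu)\le\frac{|\alpha_0^{1/2}-\alpha_1^{1/2}|^2}{d}\le\frac{C(d+\theta)^2}{d}.
\]
Combining these inequalities with~\eqref{expansion}, we get
\[
 \frac{\Mm v}{g'}\le C\Big(d+\theta+\frac{\theta^2}{d}\Big)-\frac{c\,\theta}{d}\le(C-c\Lambda)\,\kappa^{-2}+C\Lambda^2\kappa^{-4}.
\]
Fix $\Lambda$ so that $C-c\Lambda\le-3$. Since $g'\ge1/2$, \eqref{barrier} follows for large $\kappa$. We take $\Lambda$ large enough that the claim also holds with $B$, $F^-$, and $G(x,-p)$ in place of $A$, $F$, and $G$.

\smallskip
{\em Step 2: Approximate solutions.} For an integer $j\ge2$, let
\begin{align*}
  K_j&=\{x:|x|\le1,\ \dist(x,Z)\ge1/j\},\\
  K_j'&=\{x:|x|\le1-1/j,\ \dist(x,Z)\ge2/j\}.
\end{align*}
There is a smooth function $\psi:\mathbf{T}\to[-2,2]$ such that $\psi=-2$ near $A\cap K_j$, such that $\psi=2$ near $B\cap K_j$, and such that $\int|D\psi|$ is bounded independently of $j$. To see this, note that the boundary of the compact set $A'=\overline A\cap\overline{\BB}(0,1)$ has finite $\Hh^m$ measure. Cover that boundary by finitely many very small open balls whose perimeters have a sum bounded independently of $j$. The union $P$ of $A'$ and these balls is a neighborhood of $A'$ whose closure misses $B\cap K_j$. Let $\psi$ be a mollification of $2-4\cdot1_P$.

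Choose $\kappa$ so large that Step 1 applies, that $16\kappa^{-2}<1/j$, and that
\begin{equation}\label{ordered}
   -\omega(d_B)\le\psi\le\omega(d_A)\quad\text{on $K_j$}.
\end{equation}
Let $\lambda=\kappa^{-2}/4$. Let $\rho\ge0$ be a smooth function on $\mathbf{T}$ whose zero set is
\[
  \{x\in K_j':\omega(d_A(x))\ge-\tfrac32\ \text{ and }\ \omega(d_B(x))\ge-\tfrac32\}.
\]
For every $t\ge0$, the equation
\begin{equation}\label{penalized}
   \Mm v=\lambda v+t\rho\,(v-\psi)
\end{equation}
has a smooth solution on $\mathbf{T}$. We use the continuity method. For $t=0$, we can take $v=0$. The linearized operator is invertible because $\lambda>0$. Evaluating~\eqref{penalized} at the extrema of $v$ shows that $|v|\le2$. At a maximum point of $w$ with $w>k_0$, inequality~\eqref{jacobi} gives $0\ge\lambda w-C(1+t)$, where $C$ depends on $\rho$ and $\psi$. Thus $Dv$ is bounded a priori. The De Giorgi--Nash and Schauder estimates~\cite{GT83} then bound all higher derivatives.

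Note that $|G_p|\le C$ and $G_p\cdot p\ge c|p|-C$. Multiplying~\eqref{penalized} by $v-\psi$ and integrating therefore gives
\begin{equation}\label{energy}
   \int_{\mathbf{T}}|Dv|\le C_0,
\end{equation}
with $C_0$ independent of $j$ and $t$.

As $t\to\infty$, $v$ converges to $\psi$ locally uniformly in $\{\rho>0\}$. Indeed, suppose that $\rho\ge\rho_0>0$ on $\overline{\BB}(x_0,r)$, and let $\sigma$ be the maximum of $v-\psi-4r^{-2}|x-x_0|^2$ on that ball. If $\sigma>0$, then it is attained at an interior point. At that point $t\rho_0\sigma-2\lambda\le\Mm v\le C$, where $C$ depends on $\psi$ and $r$ but not on $t$. This bounds $(v-\psi)(x_0)$ from above by $O(1/t)$, and the lower bound is similar. Fix $t$ so large that $|v-\psi|\le1/4$ on $\partial K_j$ and on $(A\cup B)\cap K_j$.

We claim that
\begin{equation}\label{trapped}
  -\omega(d_B)-\tfrac14\le v\le\omega(d_A)+\tfrac14\quad\text{on $K_j$}.
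\end{equation}
Suppose that the maximum of $v-\omega(d_A)$ on $K_j$ is greater than $1/4$ and is attained at $x$. By~\eqref{ordered}, $v(x)>\psi(x)+1/4$, so $x$ is an interior point of $K_j$ and $d_A(x)>0$. Since $v\le2$, we have $d_A(x)<16\kappa^{-2}<1/j$. Thus a point of $\overline A$ nearest to $x$ is not in $Z$, and so it belongs to $A$. By Step 1, $\Mm v(x)\le-\kappa^{-2}$. But $\Mm v(x)\ge-2\lambda$ by~\eqref{penalized}, a contradiction. The other inequality in~\eqref{trapped} follows in the same way, using $-v$ and $B$.

Write $v_j$ and $\lambda_j$ for $v$ and $\lambda$, and note that $\lambda_j\to0$. By~\eqref{trapped} and the choice of $\rho$, the following hold in $K_j'$:
\begin{enumerate}[\upshape (i)]
\item $v_j<-1$ on $A$ and $v_j>1$ on $B$.
\item $\Mm v_j=\lambda_jv_j$ on $\{v_j>-1\}\cap\{d_B\ge1/j\}$ and on $\{v_j<1\}\cap\{d_A\ge1/j\}$.
\end{enumerate}

\smallskip
{\em Step 3: Uniform estimates away from $Z$.} Let $x_0\in\BB(0,1)\setminus Z$. Then $x_0$ lies in at most one of $A$ and $B$. We assume that $x_0\notin B$; in the other case, one argues with $-v_j$. Choose $r\le1/4$ so that $\overline{\BB}(x_0,3r)\subset\BB(0,1)\setminus(Z\cup B)$. In this step, the constants may depend on $r$ but not on $j$.

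For large $j$, property (ii) lets us apply Theorem~\ref{gradient} to $v=v_j$ in $O=\BB(x_0,3r)\times(-1,3)$, with the empty set in place of $Z$. Let $\ell=\max\{0,\log(w/k_0)\}$, and let $\Omega_s=\BB(x_0,s)\cap\{v>-7/8\}$. By~\eqref{comparable}, \eqref{caccioppoli}, and~\eqref{energy},
\[
  \int_{\Omega_{2r}}|D\ell|\,dx\le C\int_{\Omega_{2r}}w\,|\nabla\ell|\,dx\le C.
\]
Let $\varphi\ge0$ be a cutoff function that is supported in $\BB(x_0,2r)$ and equals $1$ on $\BB(x_0,r)$. Multiply the equation $\Mm v=\lambda_jv$ by $\varphi\,\ell\max\{0,v+7/8\}$ and integrate. Since $G_p\cdot Dv\ge w/2$ where $\ell>0$, we get
\[
   \int_{\Omega_r}w\,\ell\,dx\le C\int_{\Omega_{2r}}\big(\ell+|D\ell|\big)\,dx\le C.
\]
Hence the part of the graph over $\Omega_r\cap\{w>k\}$ has area at most $C/\log(k/k_0)$. Fix $k$, independent of $j$, so that this is at most $\eps_0r^n$. Now apply Theorem~\ref{gradient}(2) in the balls of radius $r$ centered at the points $(x_0,s)$ with $|s|\le1/2$. We conclude that $|Dv_j|$ is bounded on $\BB(x_0,r/2)\cap\{|v_j|\le1/2\}$, uniformly in $j$.

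\smallskip
{\em Step 4: The estimate at $Z$.} By Step 3, the truncations of the $v_j$ to $[-1/2,1/2]$ are locally uniformly Lipschitz in $\BB(0,1)\setminus Z$. A subsequence converges locally uniformly to a locally Lipschitz function $v$. By (i), $v=-1/2$ on $A$ and $v=1/2$ on $B$. On the open set $\{|v|<1/2\}$, the $v_j$ converge smoothly, by (ii) and elliptic estimates. Thus $\Mm v=0$ there, and $\int|Dv|\le C_0$.

Apply Theorem~\ref{gradient} to $v$, now with the given set $Z$, in the ball $O$ of radius $1/2$ about the origin of $\RR^{n+1}$. Since $\Sigma$ has finite area, $\area(\Sigma_k)\to0$ as $k\to\infty$. Hence $|Dv|$ is bounded on the set of $x\notin Z$ such that $|x|\le1/8$ and $|v(x)|\le1/8$. The truncation $\tilde v$ of $v$ to $[-1/8,1/8]$ therefore has bounded gradient in $\BB(0,1/8)\setminus Z$. Almost every line in any given direction misses $Z$, so $\tilde v$ is Lipschitz on $\BB(0,1/8)\setminus Z$. But $\tilde v=-1/8$ on $A$ and $\tilde v=1/8$ on $B$, and both sets accumulate at $0$. This contradiction proves the theorem.
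\end{proof}

We now turn to varifolds with small singular sets. If $V$ is an integral varifold, let $\reg V$ be the set of points of $\spt V$ near which $V$ is an integer multiple of a smooth embedded hypersurface, and let $\sing V=\spt V\setminus\reg V$.

\begin{theorem}[Unique Continuation for Singular Stationary Hypersurfaces]\label{continuation}
Let $F$ be an even elliptic integrand on $U$, and let $V$ and $W$ be $F$-stationary $m$-dimensional varifolds in $U$. Suppose that $V$ is integral, that $\spt V$ is connected, and that $\Hh^{m-1}(\sing V)=0$.
\begin{enumerate}[\upshape (1)]
\item The set $\reg V$ is connected.
\item Suppose that near each point of $\reg V\cap\spt W$, the set $\spt W$ lies on one side of $\reg V$. Then $\spt W$ either contains $\spt V$ or is disjoint from it.
\item Suppose that $W$ satisfies the same hypotheses as $V$. If $\spt V\cap\spt W$ has Hausdorff dimension greater than $m-1$, then $\spt V=\spt W$.
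\end{enumerate}
\end{theorem}

\begin{proof}
Let $Z=\sing V$, let $A$ be a component of $\reg V$, and let $B=\reg V\setminus A$. Then $A$ and $B$ are disjoint $(F,0)$-sets in $U\setminus Z$. Also, $\spt V$ has locally finite $\Hh^m$ measure, because $\Hh^m\le\mu_V$ on $\reg V$. By Theorem~\ref{separation}, $\overline A$ and $\overline B$ are disjoint. Since $\mu_V(Z)=0$, their union is $\spt V$. Thus $B$ is empty, which proves (1).

The theorem of Solomon and White~\cite{SW89} says that if the support of an $F$-stationary varifold lies on one side of a smooth, connected, $F$-stationary hypersurface and touches it, then the support contains the hypersurface. In the situation of (2), the set $\reg V\cap\spt W$ is therefore open and closed in $\reg V$. If it is nonempty, then $\spt V\subset\spt W$ by (1). If it is empty, then $\spt V\cap\spt W\subset Z$, and Theorem~\ref{main} applies.

To prove (3), note that the points at which two smooth hypersurfaces meet with finite order of contact lie in countably many $(m-1)$-dimensional submanifolds. Hence the set $J$ of points at which $\reg V$ and $\reg W$ have contact of infinite order is nonempty. Near a point of $J$, the two hypersurfaces are graphs of functions whose difference solves a linear elliptic equation with smooth coefficients. By~\cite{Aro57}, a solution that vanishes to infinite order at a point vanishes near that point. Thus $J$ is open and closed in $\reg V\setminus\sing W$. The latter set is connected, by (1) and because $\Hh^{m-1}(\sing W)=0$, and it is dense in $\spt V$. Therefore $\spt V\subset\spt W$, and the reverse inclusion follows by symmetry.
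\end{proof}

All three assertions fail if $\sing V$ is only assumed to have locally finite $\Hh^{m-1}$ measure. For example, let $V$ be the sum of two crossing hyperplanes and let $W$ be one of them.

Theorem~\ref{separation} also gives information about a single variety whose area is not known to be finite:

\begin{theorem}[Removable Sets for the Maximum Principle]\label{removable}
Let $F$ be an even elliptic integrand on $U$, and let $Z$ be a closed subset of $U$ with $\Hh^{m-1}(Z)=0$. Let $V$ be an $m$-dimensional varifold in $U\setminus Z$ that satisfies~\eqref{bounded} there, for some $h\ge0$. Then the closure $S$ of $\spt V$ is an $(F,h)$-set in $U$.
\end{theorem}

\begin{proof}
Suppose that $u|S$ has a local maximum at $q$, that $Du(q)\neq0$, and that $H_Fu(q)>h$. By Theorem~\ref{vectorfield}, $q\in Z$. After subtracting $|x-q|^4$ and shrinking $U$, we may assume that $q$ is the only maximum point and that $Du\ne0$ and $H_Fu>h$ in $U$. Let $B=\{u\ge u(q)\}\setminus Z$. If $f|B$ has a local maximum at $y$ and $Df(y)\ne0$, then comparing the level sets of $f$ and $u$ at $y$ gives
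\[
  H_Ff(y)\le H_F(-u)(y)=-H_Fu(y)<-h.
\]
Thus $B$ is an $(F,-h)$-set in $U\setminus Z$. It is disjoint from $\spt V$, and its boundary has locally finite $\Hh^m$ measure. Since $q\in S\cap\overline B$, this contradicts Theorem~\ref{separation}.
\end{proof}

In particular, in codimension one, White's maximum principle~\cite{Whi10} holds for varifolds that are stationary only in the complement of $Z$, with no bound on their mass near $Z$. The problem of extending a minimal variety itself across such a set goes back to Harvey and Lawson~\cite{HL75}. Theorem~\ref{removable} does not solve that problem, since it says nothing about the mass of $V$.

\begin{theorem}[Strong Maximum Principle for Varieties with Bounded Mean Curvature]\label{boundedversion}
Let $F$ be an even elliptic integrand on $U$, and let $h\ge0$. Let $V_i$ be $m$-dimensional varifolds in $U$ that satisfy~\eqref{bounded}, and suppose that their supports converge as sets to a closed set $S$. Let $B$ be an $(F,-h)$-set in $U$, and suppose that $\partial B$ or $\partial S$ has locally finite $\Hh^m$ measure. If $\Hh^{m-1}(S\cap B)=0$, then $S$ and $B$ are disjoint.
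\end{theorem}

The sequence $V_i$ may be constant, and no bound on its mass is required. If $B$ is the complement of a smooth open region, then the hypothesis on $B$ says that the boundary of the region has $F$-mean curvature at least $h$, with the mean curvature vector pointing into the region. The theorem allows that boundary to be singular.

\begin{proof}
Each $\spt V_i$ is an $(F,h)$-set by Theorem~\ref{vectorfield}. If $u|S$ has a local maximum at $q$, then the restriction of $u-|x-q|^4$ to $\spt V_i$ has a local maximum at a point $q_i$, where $q_i\to q$. Hence $S$ is an $(F,h)$-set. Let $Z=S\cap B$. By Theorem~\ref{vectorfield}(2), the closures of $S\setminus Z$ and $B\setminus Z$ are $S$ and $B$. These are disjoint by Theorem~\ref{separation}.
\end{proof}

\end{document}
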